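\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\o{\omega}
\def\O{\Omega}
\def\f{\varphi}
\def\e{\varepsilon}
\def\s{\sigma}
\def\a{\alpha}
\def\l{\lambda}
\def\db{\bar\partial}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\J{\mathcal{J}}
\def\Re{\mathrm{Re}}
\def\supp{\mathrm{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title{On the cohomology ring of locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A locally conformally K\"ahler (LCK) metric is strict if its Lee form $\theta$ is not exact. We prove that on a compact strict LCK manifold of complex dimension $n\ge3$, the class $[\theta]$ annihilates every product of total degree $2n-1$ of cohomology classes of degrees one and two. It follows that a compact LCK manifold with the real cohomology ring of a compact K\"ahler manifold is globally conformally K\"ahler. This proves a conjecture made by Vaisman in 1980, in every dimension and with no assumption on the Lee class. The proof treats the apex of the minimal K\"ahler cover as an isolated complex singularity.
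\end{abstract}

\maketitle

\section{Introduction}

On a compact K\"ahler manifold of complex dimension $n$, multiplication by the $(n-1)$-st power of the K\"ahler class is injective on $H^1$. We show in this paper that this one topological property separates K\"ahler metrics from those which are only locally conformal to K\"ahler metrics. All manifolds are connected, and $n\ge2$.

\begin{defi}
A Hermitian form $\o$ on a complex manifold $M$ is {\em locally conformally K\"ahler} (LCK) if $d\o=\theta\wedge\o$ for a closed $1$-form $\theta$, the {\em Lee form}. It is {\em globally conformally K\"ahler} if $\theta$ is exact, and {\em strict} otherwise.
\end{defi}

\begin{ex}\label{hopf}
The map $z\mapsto 2z$ is a homothety of the flat metric of $\C^n\smallsetminus\{0\}$, so the quotient $S^1\times S^{2n-1}$ is a strict LCK manifold. Its Lee class is proportional to the Poincar\'e dual of $S^{2n-1}$, which is the link of the missing point $0$.
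\end{ex}

Vaisman \cite{Va} proved that a compact strict LCK manifold admits no K\"ahler metric compatible with its complex structure. In the same paper he predicted that this can always be seen in the topology:

\begin{conj}[Vaisman]\label{conj}
A compact LCK manifold which satisfies all the topological restrictions of compact K\"ahler manifolds admits a K\"ahler metric.
\end{conj}

The conjecture is known for surfaces, which are K\"ahler as soon as $b_1$ is even \cite{Bu,La}, and for LCK manifolds with potential, whose $b_1$ is odd \cite{OV}. Parity arguments cannot settle it, since Oeljeklaus and Toma \cite{OT} found strict LCK threefolds all of whose odd-degree Betti numbers are even. Restrictions on the fundamental group were obtained in \cite{KK}. Recently, Gentili and Otiman \cite{GO} and Pan, Sheng and You \cite{PSY} proved that $d^c\theta$ defines a pseudoeffective class, which excludes balanced metrics, and Stanciu \cite{St} proved that a product of compact complex manifolds is never strict LCK. These recent obstructions depend on the complex structure. Our main result depends on the cohomology ring alone.

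\begin{thm}\label{tm1}
Conjecture \ref{conj} holds. More precisely, let $(M,\o)$ be a compact LCK manifold of complex dimension $n$. If there is a class $a\in H^2(M,\R)$ such that multiplication by $a^{n-1}$ is injective on $H^1(M,\R)$, then $\o$ is globally conformally K\"ahler.
\end{thm}

We deduce this from a vanishing theorem valid on every strict LCK manifold of dimension at least three.

\begin{thm}\label{tm2}
Let $(M,\o)$ be a compact strict LCK manifold of complex dimension $n\ge3$. If $\a_1,\dots,\a_m$ are closed real forms on $M$, each of degree $1$ or $2$, of total degree $2n-1$, then
$$\int_M\theta\wedge\a_1\wedge\dots\wedge\a_m=0.$$
\end{thm}

The model for this statement is a theorem on links of isolated singularities of dimension $n$: a product of classes of degrees less than $n$ vanishes if its degree is at least $n$ (see \cite{DH,PP}). Its proofs use a resolution of the singularity. No resolution is available here, since the K\"ahler cover of an LCK manifold need not extend to a complex space, as the Inoue surfaces already show.

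Our starting point is an idea of Belgun and Moroianu \cite{BM}. They study a closed Weyl connection through its minimal Riemannian cover, a {\em cone-like} space whose metric completion has a single extra point, the apex. Compactness of the quotient fixes the rate at which each natural quantity varies near the apex, and an object which is both preserved and rescaled by a homothety has to be trivial. They use this to study holonomy. We use it to do pluripotential theory at the apex.

The proof has four steps. In Section \ref{s3} we show that the apex has zero Monge--Amp\`ere capacity. In Section \ref{s4} we deform the K\"ahler metric near the apex by large potentials, and prove that classes of degree one and two keep representatives of bounded $L^2$ norm. The reason is that, up to a small error, lowering the potential cannot increase the least $L^2$ norm in a Dolbeault class. In Section \ref{s5} we deduce that each such class has a singular representative dominated by a closed positive $(1,1)$-current of finite mass near the apex. This takes the place of the extension of the class to a resolution. In Section \ref{s6} we use these representatives to show that the flux of their product through the apex is zero.

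Several tools come from elsewhere. Concentration of Monge--Amp\`ere mass goes back to Demailly and P\u aun \cite{DP}, and its combination with the duality arguments of \cite{HL,La} to Chiose \cite{Ch}. Our regularizations adapt those of B\l ocki and Ko\l odziej \cite{BK} and of Demailly \cite{De2}. The sign in Section \ref{s4} is that of Siu's $\partial\db$-Bochner formula \cite{Si}, and Lemma \ref{harm} uses the Fourier--Laplace method for periodic ends \cite{Ta}.

\section{The minimal K\"ahler cover and its suspension}\label{s2}

Until the end of Section \ref{s6}, $(M,J,\o)$ is a compact strict LCK manifold of dimension $n\ge3$. We normalize $dd^c=i\partial\db$. After a conformal change we may assume that $dd^c\o^{n-1}=0$ \cite{Ga}. Unless otherwise stated, constants $C$ depend only on $(M,\o)$ and on the closed forms $\a_i$.

\subsection{The suspension}
Let $\pi:M_0\to M$ be the smallest cover on which $\pi^*\theta=-df_0$ is exact. The deck group acts by homotheties of the K\"ahler form $e^{f_0}\pi^*\o$. This is the cone-like space of \cite{BM}, and its apex is approached as $f_0\to-\infty$. When the deck group has rank greater than one, the level sets of $f_0$ are not compact. To treat all ranks together we work on
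$$N:=M\times\R,$$
with coordinate $s$ on $\R$, foliated by $\ker(ds+\theta)$. The leaves are the copies $x\mapsto(\pi(x),f_0(x)+\mathrm{const})$ of $M_0$.

From now on, forms and differential operators on $N$ are {\em leafwise}. Thus a form on $N$ is a form on $M$ depending on $s$, and $d=d_M-\theta\wedge\partial_s$. We call a form {\em smooth} if it is continuous on $N$ together with all its leafwise derivatives. The form
$$\o_0:=e^s\o$$
is K\"ahler. Translations in $s$ preserve the foliation and act by holomorphic homotheties. For a $2n$-form $\eta$ we put $\int\eta:=\int_\R\big(\int_M\eta\big)ds$. Over a ball of $M$, this amounts to integrating on each plaque, and then over the line of plaques with Lebesgue measure. Hence Stokes' formula holds for compactly supported forms.

A $q$-form on $M$ has $\o_0$-norm $O(e^{-qs/2})$, while $\o_0^n=e^{ns}\o^n$. We will often use the following consequence: if $0<q<n$, a $q$-form which is polynomial in $s$ is square integrable on $\{s\le1\}$ and bounded on $\{s\ge0\}$, with respect to $\o_0$.

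We fix a smooth non-increasing function $\zeta=\zeta(s)$, equal to $1$ for $s\le0$ and to $0$ for $s\ge1$. We take it to be the convolution of another such function with a smooth compactly supported probability density.

\subsection{Potentials}
We write $\o_\f:=\o_0+dd^c\f$.

\begin{defi}
A {\em smooth potential} is a smooth function $\f\le0$ on $N$ with $\o_\f\ge0$, which vanishes for $s\gg0$ and is constant for $s\ll0$. A {\em potential} is a uniform limit of smooth potentials whose differentials are supported in a fixed compact set.
\end{defi}

The currents $\o_\f^j$ are defined on each plaque as in \cite{BT}, and are weakly continuous under uniform limits. We refer to \cite[Chapters I and III]{De} for regularized maxima, the Chern--Levine--Nirenberg inequalities and Lelong's monotonicity formula. The positive and negative parts $(\cdot)_\pm$ of a real form or current of bidegree $(1,1)$ or $(n-1,n-1)$ are taken with respect to $\o_0$. We set
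$$V(\f):=\int_{\{\f<0\}}\o_\f^n,\qquad D(\f):=\int(dd^c\f)_-\wedge\o_0^{n-1},$$
$$E(\f):=\sum_{j=0}^n\int(-\f)\,\o_\f^j\wedge\o_0^{n-j}.$$

\begin{lem}\label{basic}
Let $\f$ be a potential.
\begin{enumerate}
\item[(i)] The current $\o_\f^j-\o_0^j$ has compact support and vanishes on closed smooth forms.
\item[(ii)] The integrals $\int_{\{\f<0\}}\o_\f^j\wedge\o_0^{n-j}$ and $\int(-\f)\o_\f^j\wedge\o_0^{n-j}$ are non-decreasing in $j$. The functional $E$ is convex and non-increasing.
\item[(iii)] If $\psi\ge\f$ is a potential, then $\o_\f^j\le\o_\psi^j$ on $\{\f=\psi\}$, for $j\in\{1,n-1,n\}$.
\item[(iv)] $D(\f)\le V(\f)$.
\item[(v)] Let $\f$ be smooth, let $\l_1,\dots,\l_n$ be the eigenvalues of $\o_\f$ with respect to $\o_0$, and let $\l_I:=\prod_{i\in I}\l_i$. Then $\int\sum_I|\l_I-1|\,\o_0^n\le CD(\f)$.
\end{enumerate}
\end{lem}

\begin{proof}
As $d^c\f$ has compact support, (i) is Stokes' formula. For the same reason, if $\f$ is smooth, $T$ is a closed positive $(n-1,n-1)$-form and $f$ is non-increasing, then
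$$\int f(\f)\,dd^c\f\wedge T=-\int f'(\f)\,d\f\wedge d^c\f\wedge T\ge0.$$
So $\int f(\f)\o_\f^j\wedge\o_0^{n-j}$ is non-decreasing in $j$, and this passes to uniform limits. Take $f(x)=-x$, or let $f$ increase to the indicator function of $(-\infty,0)$. The first two derivatives of $E$ in a direction $h$ are $-(n+1)\int h\,\o_\f^n$ and $n(n+1)\int dh\wedge d^ch\wedge\o_\f^{n-1}$. This proves (ii).

The functions $\max(\f+\e,\psi)$ equal $\f+\e$ near $\{\f=\psi\}$ and converge uniformly to $\psi$. So (iii) follows from the upper semicontinuity of the mass of a compact set under weak limits. This argument is local, and applies to any two continuous plurisubharmonic functions.

By (iii), (i) and (ii),
$$D(\f)\le\int_{\{\f<0\}}\o_0^n+\int_{\{\f=0\}}(\o_0-\o_\f)\wedge\o_0^{n-1}=\int_{\{\f<0\}}\o_\f\wedge\o_0^{n-1}\le V(\f).$$
Finally, $\int\sum_{|I|=j}(\l_I-1)\o_0^n=0$ by (i), and $(1-\l_I)_+\le\sum_i(1-\l_i)_+$. This gives (v).
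\end{proof}

\begin{lem}\label{mass}
If $\f\ge-1$ is a smooth potential and $1\le p\le n$, then $\int_{\{s\le1\}}\o^{n-p}\wedge\o_\f^p\le C$.
\end{lem}

\begin{proof}
Let $m_p(j)$ be the same integral over $\{s\le j\}$, let $\zeta_j:=\zeta(s-j)$, and let $c$ be the value of $\f$ for $s\ll0$. Then
$$m_p(j)\le\int\Big(\zeta_j\,\o^{n-p}\wedge\o_0+(\f-c)\,dd^c(\zeta_j\o^{n-p})\Big)\wedge\o_\f^{p-1}.$$
For $p=1$ the form $dd^c(\zeta_j\o^{n-1})$ has compact support, so $m_1(j)\le C_j$. For $p\ge2$ we get $m_p(j)\le C_j\,m_{p-1}(j+1)$.
\end{proof}

\begin{lem}\label{liou}
Let $\O$ be a smooth K\"ahler form on $N$, equal to $\o_0$ outside a compact set. Let $v\ge0$ belong to $L^2(\O)$. If $v$ is locally Lipschitz and $\O$-subharmonic on almost every plaque, then $v=0$.
\end{lem}

\begin{proof}
The function $P(v):=v^2/(1+v)$ is increasing, strictly convex, and at most $\min(v,v^2)$. Put $\chi_j:=\zeta(s-j)(1-\zeta(s+j+1))$. Since $|\Delta\chi_j|\le Ce^{-s}$ for large $j$, we have
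$$\int\chi_jP''(v)|dv|^2\,\O^n\le\int P(v)\,|\Delta\chi_j|\,\O^n\le Ce^{j-nj/2}\|v\|+Ce^{-j}\|v\|^2.$$
This tends to $0$, so $v$ is constant along the leaves. It is therefore invariant under the translation in $s$ by a non-zero period of $\theta$. This translation rescales the finite integral $\int v^2\o_0^n$, which must then vanish.
\end{proof}

\section{Envelopes and the capacity of the apex}\label{s3}

The potentials used below all come from the following construction.

\begin{prop}\label{env}
Let $A\ge1$ and $k\in\{1,n-1\}$. Let $\tau$ be a smooth positive definite $(1,1)$-form on $N$, and let $\varrho\ge0$ be a smooth function with compact support. Let $g:N\to[-A,0]$ be continuous, equal to $-A$ for $s\ll0$ and to $0$ for $s\gg0$. Then there is a potential $u$, with $-A\le u\le g$, such that:
\begin{enumerate}
\item[(a)] $\o_u^n\le(\varrho\tau)^k\wedge\o_u^{n-k}$ on $\{u<g\}$;
\item[(b)] $u$ is a uniform limit of smooth potentials $\f$, with differentials supported in a fixed compact set, such that $-A\le\f\le u$, $\ \limsup D(\f)\le CV(u)$, and
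$$(\varrho\tau)^k\le n2^k\,\o_\f^k\quad\text{on }\{\f\ge-A/2\}.$$
\end{enumerate}
The constant $C$ depends only on $(M,\o)$.
\end{prop}

We use the following case of a theorem of Guan and Sun \cite{GS}. On a closed ball of $\C^n$, let $\o_0$ and $\tau$ be smooth Hermitian forms, and let $h>0$ be smooth. Then for any smooth boundary values there is a smooth solution $w$ of
\begin{equation}\label{gs}
\o_w>0,\qquad\o_w^n=h^k\,\tau^k\wedge\o_w^{n-k}.
\end{equation}
Their theorem requires a subsolution with the given boundary values. On a ball one is obtained by adding a large multiple of $|z|^2-1$ to any extension of these values.

\begin{proof}[Proof of Proposition \ref{env}]
In this proof $C'$ denotes constants depending on all the data. The function
$$F(\gamma):=\big(\gamma^n/(\tau^k\wedge\gamma^{n-k})\big)^{1/k}$$
is increasing, concave and homogeneous of degree one on positive $(1,1)$-forms, hence superadditive. We extend it by zero to degenerate forms. Simultaneous diagonalization shows that $F(\gamma)\ge\varrho/2$ implies $(\varrho\tau)^k\le n2^k\gamma^k$.

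Put $B:=-A\,\zeta(s-K)$, with $K$ so large that $\o_B>0$, $B\le g$, and $B=-A$ on $\supp\,\varrho$. Fix a compact slab $W=M\times[s_1,s_2]$ whose interior contains $\supp\,\varrho$, $\supp\,dB$ and the closure of $\{B\ne g\}$. Let $\F$ be the set of continuous functions $v$ with $B\le v\le g$ and
\begin{equation}\label{sub}
\o_v\ge0,\qquad F(\o_v)\ge\varrho\,(1+v/A).
\end{equation}
The last inequality is required of the absolutely continuous part of $\o_v$, almost everywhere on each leaf. Note that $B\in\F$.

By Jensen's inequality, the convolution $v_r$ of $v\in\F$ at scale $r$, in a coordinate chart of a plaque meeting $W$, satisfies
\begin{equation}\label{conv}
F(\o_{v_r}+\e_r\o)\ge\varrho\,(1+v_r/A),
\end{equation}
where $\e_r\to0$ does not depend on $v$. Conversely, \eqref{conv} implies \eqref{sub} by Lebesgue differentiation. Using regularized maxima, we see that $\F$ is stable under finite maxima and uniform limits. We define $u:=\sup\F$.

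{\em Step 1: regularization.} Cover $M$ by finitely many coordinate balls $\{|z_i|<3\}$ such that the balls $\{|z_i|<1\}$ still cover $M$. For $v\in\F$, let $v_i$ be its leafwise convolution at scale $r$ in the $i$-th chart, and let $\hat v$ be its supremum over leafwise $\o$-balls of radius $r$. The functions $v+C'|z_i|^2$ are plurisubharmonic and uniformly bounded on the plaques meeting $W$. As in \cite{BK}, convexity in $\log r$ of their suprema over balls, together with Harnack's inequality, gives $|v_i-\hat v|\le C'/|\log r|$ on $W\cap\{|z_i|\le2\}$. After enlarging $\e_r$, we thus have $|v_i-\hat v|\le\e_r$ and $v\le\hat v\le g+\e_r$.

Let $w$ be the regularized maximum, with parameter $\e_r$, of the functions $v_i-5\e_r|z_i|^2$ for which $|z_i|<2$. Those with $|z_i|^2\ge2$ do not contribute, so $w$ is smooth on $W$. Moreover $|w-\hat v|\le C'\e_r$, and $dd^cw$ is bounded below by a convex combination of the forms $dd^cv_i-C'\e_r\o$. Hence $w$ satisfies \eqref{conv} with $C'\e_r$ in place of $\e_r$.

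For small $t>0$ put $w':=(1-t)w-tA-t$, so that $\o_{w'}=(1-t)\o_w+t\o_0$. If $r=r(t)$ is small enough, then on $W$
$$v-C't\le w'\le g-t/2,\qquad\o_{w'}>0,\qquad F(\o_{w'})\ge\varrho\,\big(1+(w'+t)/A\big).$$
For small $t$, the last inequality also holds for $B$. Let $v^t$ be the regularized maximum of $w'$ and $B$ with parameter $t/8$. It equals $B$ wherever $g=B$, and we extend it by $B$ outside $W$. Then $v^t$ is a smooth potential, $v^t\in\F$, and $v^t\ge v-C't$. Its leafwise gradient has a bound which depends on $t$ but not on $v$.

{\em Step 2: continuity and property} (b). The inequalities $u\ge v^t\ge v-C't$ show that $u$ is uniformly continuous along the leaves. Also, for $v\in\F$ the function
$$\max\big((1-t)\,v(\cdot\,,s+a)-tA-t,\ B\big)$$
belongs to $\F$ when $|a|$ is small in terms of $t$. So $u$ is continuous on $N$. By Dini's theorem it is a uniform limit of elements of $\F$, whence $u\in\F$ and $u-C't\le u^t\le u$.

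We take $\f=u^t$, and it remains to estimate $D(u^t)$. The trace of the negative part is a convex non-increasing function of a Hermitian matrix. Therefore each chart contributes at most $D(u)+o(1)$ as $t\to0$. The function $B$ contributes at most the $\o_0$-volume of $W\cap\{B<0,\ u\le B+C't\}$, whose limit is at most $\int_{\{u<0\}}\o_0^n$. Now (b) follows from Lemma \ref{basic} (ii) and (iv).

{\em Step 3: property} (a). Let $\{|z|\le1\}$ be a closed ball in a plaque, contained in $\{u<g\}$, and put $h:=\varrho(1+u/A)$. Choose smooth functions $h_j$ on this ball with $h+1/j\le h_j\le h+2/j$. Let $w_j$ solve \eqref{gs} for $h_j$, with boundary values between $u-1/j$ and $u$.

We claim that $w_j\le u$. Otherwise $\mu:=\max(w_j-u)>0$. Let $c$ be the transverse coordinate, with $c=0$ on our plaque, and consider $w_j(z)-\mu+\eta-\Lambda c^2$ for $|z|\le1$, $|c|\le c_0$. Choose $\eta>0$ small, then $c_0$ small, then $\Lambda$ large. This function is then less than $u$ on the boundary of its domain and less than $g$ inside. It satisfies \eqref{sub}, because of the margin $1/j$. Its maximum with $u$ belongs to $\F$ and exceeds $u$ at some point, which is absurd.

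On the other hand, by \eqref{conv} the function $u_r+C'(\e_r+1/j)(|z|^2-1)$ is a smooth strict subsolution of the equation of $w_j$ for small $r$. The maximum principle gives $w_j\ge u-C'/j$. So $w_j\to u$ uniformly, and \eqref{gs} passes to the limit. Since $h\le\varrho$, this proves (a).
\end{proof}

Our first application says that the apex has zero capacity.

\begin{cor}\label{pole}
For every $A\ge1$ there is a potential $\psi\ge-A$, equal to $-A$ for $s\ll0$, with $V(\psi)\le1/A$. It has smooth approximations as in Proposition \ref{env} {\em(b)}.
\end{cor}

\begin{proof}
Let $\psi$ be the envelope for $\varrho=0$ and $g:=-A\,\zeta(2+s/L)$. Then $\o_\psi^n$ is carried by $\{\psi=g\}$. We have $-CAL^{-1}\o\le dd^cg\le CAL^{-1}\o$, and $dd^cg$ is supported in $\{-2L\le s\le-L\}$. In this slab, add $CAL^{-1}|z|^2$ locally to both $\psi$ and $g$ and apply the local form of Lemma \ref{basic} (iii). This gives $\o_\psi^n\le C(e^s+A/L)^n\o^n$. As $g=0$ for $s\ge-L$, we obtain
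$$V(\psi)\le C\big(e^{-nL}+A^nL^{1-n}\big),$$
which tends to $0$ as $L\to\infty$.
\end{proof}

\section{Representatives of bounded energy}\label{s4}

In this section $\a$ is a closed real $q$-form on $M$, with $q\in\{1,2\}$. The point of the next result is that its bound does not depend on the depth $A$ of the potential.

\begin{prop}\label{energy}
Let $A\ge1$, and let $\f_0\ge-1$ and $\f_1\ge-A$ be smooth potentials with $D(\f_0),D(\f_1)\le C_0$. Assume that there is a smooth function $\chi:N\to[0,1]$, equal to $0$ for $s\ll0$ and equal to $1$ for $s\gg0$ and near $\supp\,d\f_1$, such that
\begin{equation}\label{cut}
d\chi\wedge d^c\chi\le A^{-1}\o_{\f_0},\qquad\int_{\supp\,d\chi}\o_0^n\le1.
\end{equation}
Put $\O:=\o_{(\f_0+\f_1)/4}$. Then there is a smooth real $(q-1)$-form $\xi$ with compact support such that
$$\|\zeta\a+d\xi\|_{L^2(\O)}\le C,$$
where $C$ depends only on $(M,\o)$, $\a$ and $C_0$.
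\end{prop}

We first construct a harmonic representative for $\o_0$. We then estimate the $(0,q)$-component, and finally the $(1,1)$-component.

\begin{lem}\label{harm}
There is a real $(q-1)$-form $\xi_h$, polynomial in $s$, such that $\s_h:=(\a+d\xi_h)^{0,q}$ satisfies $\db^*\s_h=0$ with respect to $\o_0$.
\end{lem}

\begin{proof}
For $z\in\C$ put $\db_z:=\db_M-z\,\theta^{0,1}\wedge$, so that $\db(e^{zs}\eta)=e^{zs}\db_z\eta$ for forms $\eta$ on $M$. Let $\delta_z$ be the adjoint of $\db_{q-n-\bar z}$ on $(M,\o)$. It depends holomorphically on $z$, and on $(0,q)$-forms $\db^*(e^{zs}\eta)=e^{(z-1)s}\delta_z\eta$. Consider the equation
\begin{equation}\label{pencil}
(\delta_z\db_z+\db_z\delta_z)\,\eta=-\delta_z\a^{0,q}
\end{equation}
for a $(0,q-1)$-form $\eta$ on $M$. On the line $\Re\,z=(q-n)/2$, the operator $\delta_z$ is the adjoint of $\db_z$. By Hodge theory, \eqref{pencil} is solvable there, and every solution satisfies
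\begin{equation}\label{cocl}
\delta_z(\a^{0,q}+\db_z\eta)=0.
\end{equation}

Fix a disc containing $0$ and a segment of this line. The operator in \eqref{pencil} differs from a fixed Laplacian by terms of order at most one. Its compression to the sum of the sufficiently high eigenspaces of that Laplacian is therefore invertible for all $z$ in the disc. This reduces \eqref{pencil} to a finite linear system with holomorphic coefficients. Being solvable along a segment, the system has a meromorphic solution $\eta(z)$, and \eqref{cocl} holds identically by analytic continuation.

The residue $\eta_h$ of $z^{-1}e^{zs}\eta(z)$ at $0$ is polynomial in $s$ and satisfies $\db^*(\a^{0,q}+\db\eta_h)=0$. For $q=2$ we take $\xi_h:=2\,\Re\,\eta_h$. For $q=1$ we take $\xi_h:=\Re\,\eta_h$. This works because, on a K\"ahler manifold, $\db^*$ maps the $(0,1)$-part of a closed real form to a real function.
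\end{proof}

\begin{lem}\label{dolb}
Under the assumptions of Proposition \ref{energy}, there is a smooth real form $\xi$ with compact support such that $\|(\zeta\a+d\xi)^{0,q}\|_{L^2(\O)}\le C$.
\end{lem}

\begin{proof}
Put $\O_t:=\o_{(\f_0+t\f_1)/4}$ for $0\le t\le1$. Then $\O_t\ge\o_0/2$, and by Lemma \ref{basic} (v) the eigenvalues of $\O_t$ satisfy
\begin{equation}\label{dev}
\int\sum_I|\l_I-1|\,\o_0^n\le C.
\end{equation}
For $(0,q)$-forms write $[y,y']:=i^{q^2}\,\overline{y'}\wedge y$, and normalize the $L^2$ norms by $\|y\|_t^2=\int[y,y]\wedge\O_t^{n-q}$. Define
$$\kappa:=\big((1-\zeta)\a+d((1-\zeta)\xi_h)\big)^{0,q}.$$
This form is bounded with respect to $\o_0$, and $\kappa-\s_h$ belongs to $L^2(\o_0)$. Let $\mathcal H$ be the $L^2$ closure of the set of forms $(\zeta\a+d\xi)^{0,q}$, with $\xi$ smooth, real and compactly supported. For $y\in\mathcal H$ the form $y+\kappa$ is $\db$-closed. Its energy is infinite in general, so we use the renormalized energy
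\begin{align*}
\J_t(y):={}&\|y\|_t^2+\int\big(2\,\Re[y,\kappa]+[\kappa,\kappa]\big)\wedge(\O_t^{n-q}-\o_0^{n-q})\\
&+2\,\Re\int[y,\kappa-\s_h]\wedge\o_0^{n-q}.
\end{align*}
Since $\l_i\ge1/2$, we have $(\l_I-1)^2/\l_I\le C|\l_I-1|$. In a frame diagonalizing $\O_t$ and $\o_0$, the Cauchy--Schwarz inequality and \eqref{dev} then give
\begin{equation}\label{coer}
\tfrac12\|y\|_t^2-C\le\J_t(y)\le2\|y\|_t^2+C.
\end{equation}
Let $y_t$ be the minimizer of $\J_t$ on $\mathcal H$, and let $e(t):=\J_t(y_t)$. Lemma \ref{mass} bounds $\|\zeta\a^{0,q}\|_0$, so $e(0)\le C$.

Put $\s:=y_t+\kappa$. Because $\db^*\s_h=0$ for $\o_0$, the Euler--Lagrange equation reads $\Re\int[\s,(d\xi)^{0,q}]\wedge\O_t^{n-q}=0$ for all $\xi$. Thus $\db^*\s=0$ for $\O_t$. (For $q=1$ the imaginary part vanishes because $\s+\bar\s$ is closed.) By interior elliptic estimates, $\s$ is smooth on almost every plaque, and its leafwise derivatives are locally square integrable on $N$.

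By the K\"ahler identities, $\partial\s$ is primitive. The Hodge--Riemann relations show that $Q:=[\s,\s]\wedge\O_t^{n-q-1}$ satisfies
$$dd^cQ=c\,|\partial\s|^2\,\O_t^n,\qquad|d^cQ|\le C|\s|\,|\partial\s|,$$
with a constant $c>0$, the norms being those of $\O_t$. The function $\f_1\chi^2$ has compact support and differential $d\f_1+2\f_1\chi\,d\chi$. Using $-A\le\f_1\le0$, we get
\begin{align*}
\int dd^c\f_1\wedge Q&=\int\f_1\chi^2\,dd^cQ+2\int\f_1\chi\,d\chi\wedge d^cQ\\
&\le\int|\f_1|\,\big(-c\chi^2|\partial\s|^2+C\chi\,|d\chi|\,|\s|\,|\partial\s|\big)\,\O_t^n\\
&\le CA\int|d\chi|^2|\s|^2\,\O_t^n\ \le\ C\big(\|y_t\|_t^2+1\big).
\end{align*}
The last step uses \eqref{cut}, \eqref{dev} and $\O_t\ge\o_{\f_0}/4$.

The function $e$ is Lipschitz, and wherever it is differentiable
$$e'(t)=(\partial_t\J_t)(y_t)=\tfrac{n-q}4\int dd^c\f_1\wedge Q.$$
With \eqref{coer} this gives $e'\le C(e+C)$. So $e(1)\le C$, and $\|y_1\|_1\le C$. It remains to approximate $y_1$ in $\mathcal H$.
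\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
For $q=1$, Lemma \ref{dolb} is the statement. Let $q=2$, take $\xi$ from that lemma, and write $x:=d\xi$ and $y:=\zeta\a+x$. By Lemma \ref{liou} there are no non-zero harmonic functions in $L^2(\O)$. So the Laplacians of compactly supported functions $f$ are dense in $L^2(\O)$. After adding a suitable $d^cf$ to $\xi$, which does not change $y^{0,2}$, we may assume that $\|\Lambda_\O y\|\le1$. Every real $2$-form satisfies
\begin{equation}\label{hr}
|y|^2\,\O^n=\big((\Lambda_\O y)^2+4|y^{0,2}|^2\big)\,\O^n-n(n-1)\,y^2\wedge\O^{n-2}.
\end{equation}
It is therefore enough to prove that
\begin{equation}\label{goal}
\Big|\int y^2\wedge\O^{n-2}\Big|\le C\big(1+\|y\|\big),
\end{equation}
where $\|y\|$ is the norm in $L^2(\O)$. Put $\ell(x):=\int\zeta\a\wedge x\wedge\o_0^{n-2}$. Stokes' formula and Lemma \ref{basic} (i) give
\begin{align*}
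\int y^2\wedge\O^{n-2}={}&\int\zeta^2\a^2\wedge\o_0^{n-2}+2\ell(x)\\
&-\int\big((1-\zeta)^2\a^2+2(1-\zeta)\,\a\wedge y\big)\wedge(\O^{n-2}-\o_0^{n-2}).
\end{align*}
The first term is a finite constant. The last integrand is at most
$$C\sum_{i<j}\big(1+\max(\l_i,\l_j)|y|_\O\big)\,|\l_{I}-1|\ \o_0^n,$$
where $I$ is the complement of $\{i,j\}$. Since $\l_i|\l_I-1|\le|\l_i\l_I-1|+|\l_i-1|$, Cauchy--Schwarz and \eqref{dev} bound its integral by $C(1+\|y\|)$.

It remains to bound $\ell(x)$. For every $x'=d\xi'$ with $\xi'$ compactly supported, \eqref{hr} applied to $\o_0$ gives $\|x'\|^2=\|\Lambda x'\|^2+4\|x'^{\,0,2}\|^2$ in $L^2(\o_0)$. As $\ell$ is continuous on $L^2(\o_0)$, there are a function $v$ and a $(0,2)$-form $w$ in $L^2(\o_0)$, independent of $\O$, such that
\begin{equation}\label{riesz}
\ell(x')=\int v\,x'\wedge\o_0^{n-1}+\Re\int[x'^{\,0,2},w]\wedge\o_0^{n-2}.
\end{equation}

We claim that $v$ can be chosen bounded. If $\zeta$ is translated by $a$, we may replace $v$ by $e^{-a}v(\cdot\,,s-a)$. Since $\zeta$ is a convolution, we may thus assume that $\partial_sv\in L^2$. Taking $x'=dd^cf$ in \eqref{riesz} gives
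$$dd^cv\wedge\o_0^{n-1}=dd^c(\zeta\a^{1,1})\wedge\o_0^{n-2}.$$
The right hand side is smooth, and it is supported in $\{0\le s\le1\}$ because $dd^c\a^{1,1}=0$. Elliptic estimates on the plaques now show that $|v|\le C$ on $\{-1\le s\le2\}$. Then $(|v|-C)_+$ is subharmonic on $N$, and it vanishes by Lemma \ref{liou}. This proves the claim.

Let $\l$ be the largest of the $\l_i$. Then $|y\wedge\o_0^{n-1}|\le C\l\,|y|_\O\,\o_0^n$ and $\l\,\o_0^n\le C\O^n$. Hence, by \eqref{dev},
$$\Big|\int v\,y\wedge\o_0^{n-1}\Big|\le C\|y\|\Big(\int v^2\l\,\o_0^n\Big)^{1/2}\le C\|y\|.$$
Inserting $x=y-\zeta\a$ in \eqref{riesz} yields $|\ell(x)|\le C(1+\|y\|)$. This proves \eqref{goal}.
\end{proof}

\section{Domination by closed positive currents}\label{s5}

By a {\em current} on $N$ we mean a leafwise form whose coefficients are Radon measures on $N$. Functions are identified with measures by means of $\o^n\,ds$.

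\begin{defi}
Let $\a$ be a closed real form on $M$, of degree $q\in\{1,2\}$. A current $\beta$ {\em represents} $\a$ if $\int(\beta-\a)\wedge\eta=0$ for all closed smooth forms $\eta$ with compact support. A positive $(1,1)$-current $\Theta$ {\em dominates} $\beta$ if, for all continuous leafwise vector fields $X,Y$,
\begin{align*}
2\beta(X)&\le\Theta(X,JX)+1&&(q=1),\\
2\beta(X,Y)&\le\Theta(X,JX)+\Theta(Y,JY)&&(q=2).
\end{align*}
We denote by $\B$ the set of positive $(1,1)$-currents $\Theta$ such that $\Theta\le\o_0+\Theta'$ for some $\Theta'\ge0$ with $\int\Theta'\wedge\o_0^{n-1}\le1$.
\end{defi}

A representative is closed. A form dominated by a Hermitian form $\tau$ satisfies $|\beta|_\tau\le C$. The set $\B$ is convex and weakly compact.

\begin{thm}\label{dom}
Every closed real form $\a$ of degree $1$ or $2$ on $M$ has a representative which is dominated by a closed current $\Theta\in C\B$.
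\end{thm}

We prove the dual statement first.

\begin{lem}\label{dual}
Let $\Xi$ be a smooth real $(2n-3)$-form with compact support, and let $H:=(d\Xi)^{n-1,n-1}$. Assume that $H_-\le\o_0^{n-1}$ and $\int\o_0\wedge H_-\le1$. Then $\a$ has a representative dominated by a current $T\in C_1\B$ with $\int T\wedge H\le C_1$. The constant $C_1$ does not depend on $\Xi$.
\end{lem}

\begin{proof}
Fix $A\ge1$. Constants depending on $\Xi$, but not on $A$, are denoted by $C_\Xi$.

{\em Step 1: the cut-off.} The function $\gamma(x):=1/\log(e-x)-1$ is convex and increasing on $(-\infty,0]$. It satisfies $-1\le\gamma\le0$, $\gamma(0)=0$, $\gamma'\le1$ and $\int_{-\infty}^0\sqrt{\gamma''}=\infty$. So there are $A'>A+2$ and a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[-A-2,0]$ and to $0$ near $-A'$, with $(\chi_0')^2\le\gamma''/A$.

Let $\psi$ be given by Corollary \ref{pole} for the depth $A'$. Let $\tilde\psi$ be one of its smooth approximations, with $\psi-1\le\tilde\psi\le\psi$ and $D(\tilde\psi),E(\tilde\psi)\le C$. Put
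$$\f_0:=\gamma(\tilde\psi),\qquad\chi:=\chi_0(\tilde\psi).$$
Then $D(\f_0),E(\f_0)\le C$. Moreover \eqref{cut} holds, because $\o_{\f_0}\ge\gamma''\,d\tilde\psi\wedge d^c\tilde\psi$ and $\supp\,d\chi\subset\{\psi<0\}$.

{\em Step 2: a metric adapted to $H$.} Every positive definite $(n-1,n-1)$-form is the $(n-1)$-st power of a Hermitian form. By approximating $H_+$ from above, we can thus choose $\tau$ and $\varrho$ as in Proposition \ref{env} such that
$$H_+\le4(\varrho\tau)^{n-1}\le H+G,$$
where $G$ is continuous with compact support, $0\le G\le2\o_0^{n-1}$ and $\int\o_0\wedge G\le2$. Let $u$ be the envelope for these data, with $k=n-1$ and $g:=\max(\psi,-A)$. By Stokes' formula $V(g)=V(\psi)\le1/A$. Proposition \ref{env} (a) and Lemma \ref{basic} (iii) give
\begin{equation}\label{ineq}
\o_u^n\le\tfrac14\,\o_u\wedge(H+G)+1_{\{u=g\}}\,\o_g^n.
\end{equation}
We have $H+G\ge0$, $\int\o_u\wedge H=0$, and $\o_u\le\o_0$ on $\{u=0\}$. Integrating \eqref{ineq} over $\{u<0\}$ and using Lemma \ref{basic} (ii), we get
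$$V(u)\le\tfrac14\int\o_u\wedge G+1\le\tfrac14\big(2+2V(u)\big)+1.$$
Thus $V(u)\le3$.

Next let $I:=\int(-u)\,\o_u^n$. For a smooth potential $\f$, integration by parts and Cauchy--Schwarz give
\begin{align*}
\Big|\int\f\,\o_\f\wedge H\Big|^2&=\Big|\int d\f\wedge\o_\f\wedge\Xi\Big|^2\\
&\le C_\Xi\int d\f\wedge d^c\f\wedge\o_\f\wedge\o_0^{n-2}\cdot\int_{\supp\,\Xi}\o_\f\wedge\o_0^{n-1}.
\end{align*}
The first integral on the right is at most $\int(-\f)\o_\f^n$, and the second is at most $C_\Xi(1+D(\f))$. Letting $\f\to u$, we obtain $|\int u\,\o_u\wedge H|\le C_\Xi I^{1/2}$. Multiplying \eqref{ineq} by $-u$ now gives $I\le C_\Xi I^{1/2}+I/2+1$. Hence $E(u)\le(n+1)I\le C_\Xi$.

Let $\f_1$ be a smooth approximation of $u$ as in Proposition \ref{env} (b), with $D(\f_1)\le C$ and $E(\f_1)\le C_\Xi$. It equals $-A$ on $\{\psi\le-A\}$, so $\chi=1$ near $\supp\,d\f_1$. Put $\O:=\o_{(\f_0+\f_1)/4}$ and $Z:=\{\f_1<-A/2\}$. By Proposition \ref{env} (b) and the convexity of $E$,
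\begin{equation}\label{good}
H_+\le C\,\O^{n-1}\ \text{ outside }Z,\qquad\int_Z\O^n\le C_\Xi/A.
\end{equation}

{\em Step 3: the limit $A\to\infty$.} Proposition \ref{energy} provides $y=\zeta\a+d\xi$ with $\|y\|_{L^2(\O)}\le C$. The form $\beta_A:=\a+d\xi$ satisfies $|\beta_A|_\O\le|y|_\O+C$. So $1_{N\smallsetminus Z}\,\beta_A$ is dominated by
$$T_A:=C\,1_{N\smallsetminus Z}\,(1+|y|_\O^2)\,\O.$$
From $\O\ge\o_0/2$ and \eqref{dev} we get $T_A\in C\B$. By \eqref{good},
$$\int T_A\wedge H\le C\int|y|^2_\O\,\O^n+C\int\O\wedge H_+\le C,$$
since $\int\O\wedge H_+=\int\O\wedge H_-\le1+\int(\O-\o_0)_+\wedge\o_0^{n-1}$. Finally,
$$\int_Z|\beta_A|_{\o_0}\,\o_0^n\le C\int_Z|\beta_A|_\O\,\O^n\le C_\Xi\,A^{-1/2}.$$
Any weak limit $(\beta,T)$ of the pairs $(1_{N\smallsetminus Z}\,\beta_A,T_A)$ as $A\to\infty$ therefore has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dom}]
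Let $\mathcal K$ be the set of currents in $2C_1\B$ which dominate some representative of $\a$. It is convex and weakly compact, and it is non-empty by Lemma \ref{dual}. Suppose that $0\notin d\mathcal K$. By the Hahn--Banach theorem, there is a test form $\Xi$ such that $H:=(d\Xi)^{n-1,n-1}$ satisfies $\int\Theta\wedge H>0$ for all $\Theta\in\mathcal K$.

Since $\int\o_0\wedge H=0$, we have $H_-\ne0$. Rescale $\Xi$ by the largest factor for which both assumptions of Lemma \ref{dual} hold. Then there is $T'\in\B$ with $\int T'\wedge H=-1$. Indeed, if $\int\o_0\wedge H_-=1$, take the part of $\o_0$ on the negative eigenspaces of $H$. Otherwise $\o_0^{n-1}-H_-$ is degenerate at some point, and we take a Dirac current of rank one at that point. With $T$ as in Lemma \ref{dual}, the current $T+C_1T'$ belongs to $\mathcal K$, and its pairing with $H$ is not positive. This is a contradiction.
\end{proof}

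\section{The flux through the apex}\label{s6}

Let $\a_1,\dots,\a_m$ be as in Theorem \ref{tm2}. Their representatives from Theorem \ref{dom} are singular, and must be smoothed before they can be multiplied.

\begin{lem}\label{smooth}
For all $A,L\ge1$ there are smooth representatives $\beta_i$ of the $\a_i$, and a smooth positive definite $(1,1)$-form $\tau$ dominating all of them, such that:
\begin{enumerate}
\item[(i)] $\tau\in C\B$, and $\tau\le C\o_0$ for $s\gg0$;
\item[(ii)] $\int\tau\wedge(\o_u^{n-1}-\o_0^{n-1})\le1$ for every potential $u\ge-A$ which is constant on $\{s\le-L\}$.
\end{enumerate}
The constant $C$ does not depend on $A$ or $L$.
\end{lem}

\begin{proof}
Adding the currents given by Theorem \ref{dom}, we get one closed current $\Theta\in C\B$ which dominates representatives $\beta_i'$ of all the $\a_i$. We average $\Theta$ and the $\beta_i'$ over translations in $s$, with a smooth compactly supported density. These properties are preserved, and $\Theta$ is now a continuous family of closed positive currents on the plaques. Its trace measure $\mathrm{tr}\,\Theta$, taken with respect to $\o$, gives mass at most $C(e^s+e^{-(n-1)s})$ to a leafwise unit ball at height $s$.

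Let $X_1,\dots,X_p$ be vector fields spanning $TM$, regarded as leafwise fields on $N$. For a small constant $\delta_0$ and a large parameter $K$, put
$$\delta(s):=\frac{\delta_0}{1+e^{K-s}},$$
and note that $|\delta'|\le\delta$. For $v$ in the unit ball of $\R^p$, let $\Phi_v$ be the time-one flow of $\delta(s)\sum v_jX_j$. Let $R$ be the average of the operators $\Phi_v^*$ against a smooth probability density with compact support in this ball. It commutes with $d$ and turns our currents into smooth forms. The forms $\beta_i:=R\beta_i'$ represent the $\a_i$, because each $\Phi_v$ is leafwise isotopic to the identity.

With respect to $\o$ we have $d\Phi_v\circ J-J\circ d\Phi_v=O(\delta)$. If $X$ is a unit vector and $X':=d\Phi_v(X)$, the Cauchy--Schwarz inequality for $\Theta$ gives
$$\Theta(X',JX')\le2\,\Theta\big(X',d\Phi_v(JX)\big)+C\delta^2\,\mathrm{tr}\,\Theta.$$
After averaging, we see that the $\beta_i$ are dominated by
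$$2(R\Theta)^{1,1}+C\nu\,\o,\qquad\nu:=\delta^2R(\mathrm{tr}\,\Theta).$$

Let $\mu(x,r)$ be $r^{2-2n}$ times the trace mass of $\Theta$ in the leafwise ball of radius $r$ about $x$. Then $\nu(x)\le C\mu(x,C\delta)$. By Lelong's monotonicity formula, $\mu(x,r)\le C\mu(x,r')$ for $r\le r'\le r_0$, with $r_0$ depending only on $(M,\o)$. In particular $\nu\,\o\le C\o_0$ for $s\ge0$. So the $\beta_i$ are dominated by the positive definite form
$$\tau:=(2R\Theta+C\o_0)^{1,1}+C\zeta\nu\,\o.$$
We have $\tau\le C\o_0+CR(\mathrm{tr}\,\Theta)\,\o$. The maps $\Phi_v$ move $s$ by a bounded amount and have Jacobians bounded above and below, so $\tau\in C\B$. For $s\ge K$ we have $\delta\ge\delta_0/2$, whence $\tau\le C\o_0$. This proves (i).

As $2R\Theta+C\o_0$ is closed, Lemma \ref{basic} (i) bounds the integral in (ii) by
\begin{equation}\label{err}
C\int_{\{-L\le s\le1\}}\nu\,\o\wedge\o_u^{n-1}.
\end{equation}
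On the plaques meeting this slab, write $\Theta=dd^cw$, where $w\le-1$ is plurisubharmonic with $L^1$ norm at most $C_L$. By the Riesz representation formula, $\sum_j\mu(x,2^{-j}r_0)\le C|w(x)|$ on slightly smaller plaques. Since $\delta\le Ce^{-K}$ on the slab, monotonicity gives $\nu\le C|w|/K$. The Chern--Levine--Nirenberg inequality bounds the integral of $|w|\,\o\wedge\o_u^{n-1}$ over a smaller plaque by a constant depending only on $A$ and $L$. So \eqref{err} is at most $1$ when $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm2}]
Fix $A\ge1$. Let $\psi$ be given by Corollary \ref{pole}, and choose $L$ such that $\psi=-A$ for $s\le-L$. Take $\beta_i$ and $\tau$ from Lemma \ref{smooth}, and choose $K$ such that $\tau\le C\o_0$ for $s\ge K$. Let $h>0$ be a constant, to be fixed below. Let $\varrho$ be smooth and compactly supported, with $0\le\varrho\le h$, and $\varrho=h$ on $\{-L\le s\le K\}$. Let $u$ be the envelope for these data, with $k=1$ and $g=\psi$. As in \eqref{ineq},
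$$V(u)\le h\int_{\{u<0\}}\tau\wedge\o_u^{n-1}+1.$$
By Lemma \ref{smooth} (ii),
$$\int_{\{u<0\}}\tau\wedge\o_u^{n-1}\le1+\int_{\{u<0\}}\tau\wedge\o_0^{n-1}+\int_{\{u=0\}}\tau\wedge(\o_0^{n-1}-\o_u^{n-1}).$$
By Lemma \ref{basic}, we have $0\le\o_0^{n-1}-\o_u^{n-1}\le\o_0^{n-1}$ on $\{u=0\}$, and the last two integrals are at most $V(u)$ when $\tau$ is replaced by $\o_0$. Since $\tau\in C\B$, the right hand side is at most $C_2(1+V(u))$, with $C_2$ independent of $A$ and $h$. We take $h:=1/(2C_2)$. Then $V(u)\le3$, and so $E(u)\le CA$.

Let $\f$ be a smooth approximation of $u$ as in Proposition \ref{env} (b), with $E(\f)\le CA$, and put $\O:=\o_\f+\o_0$. On $\{\f\ge-A/2\}$ we have $s>-L$, hence $\tau\le C\O$ and $|\beta_i|_\O\le C$. Moreover,
$$\int d\f\wedge d^c\f\wedge\O^{n-1}\le\int(-\f)\,\O^n\le CA,\qquad\int_{\{\f\le-A/4\}}\O^n\le C.$$
The function $\chi:=1-\zeta(2+4\f/A)$ equals $0$ for $s\ll0$ and $1$ for $s\gg0$. Its differential is supported in $\{-A/2\le\f\le-A/4\}$. Therefore
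\begin{equation}\label{flux}
\Big|\int d\chi\wedge\beta_1\wedge\dots\wedge\beta_m\Big|\le\frac CA\int_{\{\f\le-A/4\}}|d\f|_\O\,\O^n\le CA^{-1/2}.
\end{equation}

The form $d\chi$ is closed with compact support, so in the left hand side we may replace the $\beta_i$ by the $\a_i$, one after the other. By Stokes' formula we may then replace $\chi$ by $1-\zeta(s)$, whose leafwise differential is $\zeta'(s)\,\theta$. Thus \eqref{flux} says that
$$\Big|\int_M\theta\wedge\a_1\wedge\dots\wedge\a_m\Big|\le CA^{-1/2}.$$
The theorem follows by letting $A\to\infty$.
\end{proof}

\section{Examples and applications}

\subsection{Vaisman's conjecture}

\begin{proof}[Proof of Theorem \ref{tm1}]
Let $n\ge3$, and suppose that $\o$ is strict. By Theorem \ref{tm2}, $[\theta]\cup a^{n-1}\cup b=0$ for every $b\in H^1(M,\R)$. Poincar\'e duality gives $[\theta]\cup a^{n-1}=0$. Since $[\theta]\ne0$, this contradicts the assumption on $a$.

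If $n=2$, the alternating form $(b,b')\mapsto\int_Ma\cup b\cup b'$ is non-degenerate, so $b_1(M)$ is even. Then $M$ admits a K\"ahler metric \cite{Bu,La}, and $\theta$ is exact by Vaisman's theorem \cite{Va}.
\end{proof}

\begin{cor}
Let $M$ be a compact manifold of real dimension $2n$. In each of the following cases, no complex structure on $M$ admits a strict LCK metric:
\begin{enumerate}
\item the graded ring $H^*(M,\R)$ is isomorphic to that of a compact K\"ahler manifold;
\item $n\ge3$, and $H^*(M,\R)$ is generated by its elements of degree at most two.
\end{enumerate}
\end{cor}

\begin{proof}
The first case follows from Theorem \ref{tm1} and the hard Lefschetz theorem. The second follows from Theorem \ref{tm2} and Poincar\'e duality.
\end{proof}

This applies, for instance, to every complex structure on the smooth manifold underlying a product of compact K\"ahler manifolds, whether or not it is the product structure considered in \cite{St}.

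\subsection{The range of Theorem \ref{tm2}}
Some restriction on the degrees is necessary, as the volume form of $S^{2n-1}$ in Example \ref{hopf} shows. The assumption $n\ge3$ is necessary as well.

\begin{ex}
A primary Kodaira surface is strict LCK. It has a coframe $\theta,e^1,e^2,e^3$, where $\theta$, $e^1$ and $e^2$ are closed and $de^3=e^1\wedge e^2$. The form $e^2\wedge e^3$ is closed, and $\int_M\theta\wedge e^1\wedge e^2\wedge e^3\ne0$. Our proof does not apply here, because on a surface the non-zero $2$-forms of $M$ are not square integrable near the apex.
\end{ex}

\subsection{Open problems}
The comparison with isolated singularities leaves two questions unanswered.
\begin{enumerate}
\item Does $[\theta]$ annihilate every product of total degree at least $n$ whose factors have degrees less than $n$? This would be the full analogue of the theorem on links.
\item The currents of Theorem \ref{dom} play the role of K\"ahler forms on a resolution of the apex. Can they be used to define a weight filtration on the cohomology of a compact LCK manifold?
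\end{enumerate}

\end{document}
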